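\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}

\def\A{\mathbb A}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\OO{\mathcal O}
\def\XX{\mathcal X}
\def\MM{\mathcal M}
\def\PP{\mathcal P}
\def\TT{\mathcal T}
\def\bs{\backslash}
\def\tild{\widetilde}
\def\SL{\operatorname{SL}}
\def\Ad{\operatorname{Ad}}
\def\tr{\operatorname{tr}}
\def\vol{\operatorname{vol}}
\def\norm#1{\Vert #1\Vert}
\def\sprod#1#2{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Quantum Unique Ergodicity for Metaplectic Maass Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract} : We prove quantum unique ergodicity for Hecke--Maass cusp forms on the metaplectic covers of $\SL(2)$, of every degree and over every number field containing the relevant roots of unity. For Maass forms of half-integral weight over $\Q$ this removes the Generalized Riemann Hypothesis from a theorem of Lester and Radziwi{\l}{\l}. We also bound the mass in the cusps by a negative power of the height, uniformly in the Archimedean type. As a consequence, an even Hecke--Maass cusp form for $\SL(2,\Z)$ with spectral parameter $r$ has a quadratic twist of conductor $o(r)$ with nonzero central value.

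\medskip
\noindent\textbf{Keywords} : quantum unique ergodicity, metaplectic groups, half-integral weight, escape of mass, quadratic twists

\noindent\textbf{MSC} : 11F37 (primary), 11F67, 37A44, 58J51 (secondary).

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS} predicts that the mass of a Laplace eigenfunction on a negatively curved manifold becomes equidistributed as the eigenvalue grows. For Hecke eigenfunctions on compact congruence surfaces it is a theorem of Lindenstrauss \cite{Li}, who combined a measure classification with the entropy bound of \cite{BL}. On non-compact surfaces his argument left open the possibility that mass escapes into the cusps, and this was ruled out by Soundararajan \cite{So}. The extension to $\SL(2)$ over number fields is due to Zaman \cite{Za} and to Shem-Tov and Silberman \cite{STS}.

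If a number field contains the $n$-th roots of unity, its adelic group $\SL(2)$ has the $n$-fold cover of Kubota \cite{Ku} and Moore \cite{Mo}. Automorphic forms on the double cover are the forms of half-integral weight \cite{Sh}, and the cubic cover gives Kubota's forms on hyperbolic $3$-space. The absolute value of such a form is a function on the usual arithmetic quotient, so one can again ask for equidistribution. The analytic approach is obstructed here by the lack of a triple product formula and by the non-multiplicativity of the Fourier coefficients. Petridis, Raulf and Risager \cite{PRR} related the question for Eisenstein series of weight $1/2$ to subconvexity for a double Dirichlet series. Lester and Radziwi{\l}{\l} \cite{LR} proved QUE for cusp forms in Kohnen's plus space for $\Gamma_0(4)$ under the Generalized Riemann Hypothesis. Their proof expresses the squares of the coefficients as central $L$-values, and no such expression is known for general $n$.

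The main result of this paper, Theorem \ref{que}, establishes QUE unconditionally for Hecke--Maass cusp forms on all these covers. The level may vary arbitrarily at a fixed finite set of places, and no plus space condition is imposed. We obtain no rate of convergence. The paper \cite{LR} also treats holomorphic forms of large half-integral weight. For those we prove only that mass does not escape, and their equidistribution is not settled here.

The plan of the proof is that of \cite{Li}. Its arithmetic input is prepared in Section \ref{prelim}. The basic Hecke operator on the $n$-fold cover has a number of terms growing with $n$, but the intermediate ones are governed by Gauss sums, and the extreme one satisfies a quadratic equation. This yields the three properties of a limit measure that we need. The first is recurrence, which is deduced as in \cite{Li}. The second is positive entropy, proven by the amplification method of Silberman and Venkatesh \cite{SV2}. The third is non-escape of mass. For this we take from \cite{So} the idea that many primes together propagate mass to much greater heights, against the rapid decay of cusp forms; see also \cite{dFST}. We carry it out with operators and a maximum principle, so that the Fourier coefficients are never used. The last two properties are proven in Section \ref{proofs}.

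At a complex place the classification of Einsiedler and Lindenstrauss \cite{EL} allows exceptional components attached to real forms of $\SL(2,\C)$. For $n=1$ these were excluded in \cite{STS}. We exclude them in Section \ref{main} by recurrence at one split prime.

Section \ref{application} contains an application to the first non-vanishing quadratic twist of a Maass form with spectral parameter $r$. This problem was studied by Hoffstein and Kontorovich \cite{HK} through the convexity bound for a double Dirichlet series, which corresponds here to conductors of size $r^{1+\varepsilon}$. We find a twist of conductor $o(r)$.

\section{Notation}

Let $F$ be a number field containing the full group $\mu_n$ of $n$-th roots of unity, and let $\A$ be its ring of adeles. Put $G=\SL(2)$ and
\[ m=n/\gcd(n,2). \]
We fix an embedding $\iota:\mu_n\to\C^\times$ and a finite set $S$ of places containing the Archimedean ones and those dividing $2n$. Implied constants may depend on $F$, $n$ and $S$.

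\begin{itemize}
\item $B$ and $D$ are the upper triangular and the diagonal subgroups of $G$. A subscript $v$ indicates $F_v$-points, and $G_S=\prod_{v\in S}G_v$.
\item $K_v$ is the standard maximal compact subgroup of $G_v$, and $K^S=\prod_{v\notin S}K_v$.
\item For finite $v$, the ring of integers $\OO_v$ has uniformizer $\varpi_v$ and residue field of order $q_v$. The subscript is dropped when $v$ is fixed.
\item $\XX=G(F)\bs G(\A)$. Haar measures give volume one to $\XX$ and to $K_v$, $\OO_v$ for $v\notin S$. By strong approximation, $G(F)G_v$ is dense in $G(\A)$ for every $v$. In particular $G(\A)=G(F)G_SK^S$.
\item $R$ denotes right translation.
\end{itemize}

For the following facts about the cover we refer to \cite{Ku,Mo}.

\begin{itemize}
\item $\tild G(\A)$ is the $n$-fold metaplectic cover of $G(\A)$, a central extension by $\mu_n$. A tilde denotes inverse image. The groups $\tild G_v$ at distinct places commute.
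\item The cover splits over $G(F)$ and $K^S$, which we regard as subgroups of it.
\item $u(x)$ and $\bar u(x)$ are the canonical lifts to $\tild G_v$ of the upper and lower unipotent matrices with entry $x$. They lie in $K_v$ if $v\notin S$ and $x\in\OO_v$.
\item We set $w(t)=u(t)\bar u(-t^{-1})u(t)$ and $h(t)=w(t)w(1)^{-1}$, which lifts $\operatorname{diag}(t,t^{-1})$. With $(\ ,\ )$ the $n$-th Hilbert symbol,
\begin{equation}\label{steinberg}
\begin{gathered}
u(t)=\bar u(t^{-1})w(t)\bar u(t^{-1}),\qquad h(s)h(t)=(s,t)h(st),\\
h(t)u(x)h(t)^{-1}=u(t^2x),\qquad h(t)\bar u(x)h(t)^{-1}=\bar u(t^{-2}x).
\end{gathered}
\end{equation}
\item For $v\notin S$, the character $z\mapsto(z,\varpi)$ of $\OO^\times$ has order $n$ and is trivial on $1+\varpi\OO$.
\item A function $\phi$ is genuine if $\phi(\zeta g)=\iota(\zeta)\phi(g)$ for $\zeta\in\mu_n$. If it is also left $G(F)$-invariant, then $\mu_\phi=|\phi|^2dg$ is a measure on $\XX$.
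\end{itemize}

\section{Preliminaries}\label{prelim}

\subsection{Hecke eigenforms}

Let $v\notin S$ and $a=h(\varpi^m)$. As $n$ divides $2m$, the element $a$ commutes with $h(\OO^\times)$. The intersection of the images of $K_v$ and $aK_va^{-1}$ in $G_v$ is generated by diagonal and by upper and lower unipotent matrices, so the two splittings over it agree. Hence there is a bi-$K_v$-invariant function $f$ on $\tild G_v$, with $\bar f$ genuine, which has modulus $q^{-m}$ on $\mu_nK_vaK_v$ and vanishes elsewhere. It is unique up to a phase, which we choose so that $f(g^{-1})=\overline{f(g)}$. The operator
\[ T_v=\sum_{g\in G_v/K_v}f(g)R(g) \]
on genuine $K_v$-invariant functions is then self-adjoint. The summands do not depend on the lifts of the cosets.

By a \emph{Hecke eigenform} we mean a genuine cusp form on $G(F)\bs\tild G(\A)$ of norm one, which is right $K^S$-invariant and an eigenfunction of $T_v$ for every $v\notin S$. We write $\mathfrak M$ for the weak-$*$ closure of the set of their measures $\mu_\phi$.

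\begin{remark}\label{classical}
For $F=\Q$ and $n=2$, the operator $T_p$ is a multiple of Shimura's $T(p^2)$. Thus a normalized cuspidal eigenform of half-integral weight on $\Gamma_0(4N)$ gives a Hecke eigenform in our sense, once $S$ contains the divisors of $2N$; see \cite{Sh,Ge}.
\end{remark}

\subsection{Reduction theory}

If $g\in G(\A)$ has diagonal part $\operatorname{diag}(t,t^{-1})$ in its Iwasawa decomposition, put $y(g)=|t|_\A^2$. Let $\XX_Y$ be the image of $\{y>Y\}$ in $\XX$. Its complement is compact. Since $y(g)y(\gamma g)\le1$ for $\gamma\in G(F)$ outside $B(F)$, for $Y\ge1$ we have
\begin{equation}\label{mass}
\MM(Y):=\int_{B(F)\bs\{y>Y\}}|\phi(g)|^2dg=\mu_\phi(\XX_Y)\le1 .
\end{equation}
For a cusp form $\phi$ this is a continuous and rapidly decreasing function of $Y$.

As $\phi$ is $K^S$-invariant, the integral can be computed on
\[ \mathcal Y=B(F)\bs\big(G_S\times B(\A^S)\big), \]
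using the left Haar measure on $B(\A^S)$. Let $\mathcal H$ be the space of genuine square-integrable functions on the cover of $\mathcal Y$ which are right invariant under $u(\OO_v)$ for all $v\notin S$. Let $P_Y$ be multiplication by the characteristic function of $\{y>Y\}$. Then $P_Y\phi\in\mathcal H$ and $\MM(Y)=\norm{P_Y\phi}^2$. On square-integrable functions on the cover of $\mathcal Y$, the operators $R(u(x))$ and $q^jR(h(\varpi^j))$ are unitary, and
\begin{equation}\label{shift}
P_YR(u(x))=R(u(x))P_Y,\qquad P_YR(h(\varpi^j))=R(h(\varpi^j))P_{Yq^{-2j}}.
\end{equation}

\subsection{The operators $U$ and $V$}

For $v\notin S$ and $|j|<m$, define
\begin{gather*}
U=f(a)q^{2m}\int_{\OO}R(u(x)a)\,dx,\qquad V=\overline{f(a)}R(a^{-1}),\\
\Pi_j=\sum_{x\in\varpi^{j-m}\OO^\times/\varpi^{2j}\OO}f\big(u(x)h(\varpi^j)\big)R\big(u(x)h(\varpi^j)\big).
\end{gather*}
Choosing upper triangular representatives for the cosets in the support of $f$, we find that on $K_v$-invariant functions
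\begin{equation}\label{decomp}
T_v=U+\sum_{|j|<m}\Pi_j+V.
\end{equation}
The operators on the right involve only $\tild B_v$, and they act on $\mathcal H$. There $V$ is an isometry and $U=V^*$. Operators at distinct places commute.

\begin{lemma}\label{gauss}
On $\mathcal H$ we have $\norm{\Pi_0}\le1$, and $\norm{\Pi_j}\le q^{-1/2}$ for $j\ne0$. There is a real number $c$ with $|c|\le1-q^{-1}$ such that every Hecke eigenform $\phi$, with its $T_v$-eigenvalue written as $\lambda+c$, satisfies
\begin{equation}\label{quadratic}
U^2\phi-\lambda U\phi+\phi=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $x=z\varpi^{j-m}$ with $z\in\OO^\times$. Both $x^{-1}$ and $\varpi^{2j}x^{-1}$ are integral. Thus \eqref{steinberg} gives
\[ f\big(u(x)h(\varpi^j)\big)=f\big(h(x)w(1)h(\varpi^j)\big)=\iota\big((z,\varpi)\big)^{j-m}f\big(h(\varpi^{j-m})w(1)h(\varpi^j)\big). \]
Since $0<m-j<2m$, this character of $z$ is nontrivial unless $n$ is odd and $j=0$. When it is nontrivial, its sum against any additive character of $\OO/\varpi^{m+j}\OO$ has modulus at most $q^{m+j-1/2}$. Hence
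\[ \norm{\Pi_j}\le q^{-m}q^{m+j-1/2}q^{-j}=q^{-1/2}. \]
The trivial estimate gives $\norm{\Pi_0}\le1$.

We have $UR(u(x))=U$ for $x\in\varpi^{-2m}\OO$. Therefore $U\Pi_j\phi=0$ for $j\ne0$, and $U\Pi_0\phi=cU\phi$ with
\[ c=\sum_{x\in\varpi^{-m}\OO^\times/\OO}f(u(x)). \]
This sum is real because $f(u(-x))=\overline{f(u(x))}$, and it has $q^m-q^{m-1}$ terms. Now evaluate \eqref{decomp} on $\phi$, apply $U$, and use $UV\phi=\phi$.
\end{proof}

Let $e$ denote the average over $K_v$, and put $T_{v,k}=eU^ke$ for $k\ge1$. Then
\[ T_{v,k}=\big(f(a)q^{2m}\big)^k\,eR(a^k)e. \]
The image of $K_va^kK_v$ in $G_v$ has volume $q^{2mk}(1+q^{-1})$. So $T_{v,k}$ is convolution with a function $f_k$ supported on $\mu_nK_va^kK_v$, and
\begin{equation}\label{fk}
|f_k|\le q^{-mk},\qquad \int_{G_v}|f_k|^2\le1 .
\end{equation}

\begin{lemma}\label{large}
For a Hecke eigenform $\phi$ we have $T_{v,k}\phi=s_k\phi$ with $s_k\in\R$, and
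\[ \max(|s_k|,|s_{2k}|)\ge1/3\qquad(k\ge1). \]
\end{lemma}

\begin{proof}
Put $s_0=1$. Since $T_v=(1+q^{-1})T_{v,1}$, we have $s_1=(\lambda+c)/(1+q^{-1})$. By \eqref{quadratic}, the first claim holds with $s_{k+1}=\lambda s_k-s_{k-1}$. If $\lambda=2\cos\theta$ with $\theta$ real, then $s_{2k}+1=2\cos(k\theta)s_k$, which gives the inequality. If $\lambda>2$, then $s_1\ge1$ by the bound on $c$, and induction shows that $s_{k+1}\ge s_k\ge1$. If $\lambda<-2$, the same argument applies to $(-1)^ks_k$.
\end{proof}

\section{Equidistribution of mass}\label{main}

\subsection{Statement of the main theorem}

Fix an Archimedean place $v_0$ and a genuine character $\tau$ of $\tild K_{v_0}$. Thus $\tau$ is a weight if $v_0$ is real, and it is trivial on $\operatorname{SU}(2)$ if $v_0$ is complex.

\begin{theorem}\label{que}
Let $\phi_i$ be Hecke eigenforms which transform by $\tau$ under $\tild K_{v_0}$. Suppose they are eigenfunctions of the Casimir operator at $v_0$, with eigenvalues tending to infinity in absolute value. Then for every bounded continuous function $\Psi$ on $\XX$,
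\[ \lim_{i\to\infty}\int_\XX\Psi(g)|\phi_i(g)|^2dg=\int_\XX\Psi(g)\,dg . \]
\end{theorem}

The proof is given in Section \ref{mainproof}.

\begin{remark}
Consider Hecke--Maass cusp forms of fixed weight and level on a product of hyperbolic $2$- and $3$-spaces. If their Laplace eigenvalues tend to infinity, then every subsequence has a further subsequence to which the theorem applies for some $v_0$. So QUE holds for the whole sequence.
\end{remark}

\subsection{A few technical results}

Write $D_{v_0}=MA$, where $M=D_{v_0}\cap K_{v_0}$ and $A$ consists of the matrices with positive real diagonal entries.

\subsubsection{The microlocal lift}

The following construction is a rank one form of that in \cite{SV1}. We include the proof since our functions live on a cover.

\begin{lemma}\label{lift}
In the situation of Theorem \ref{que}, every weak-$*$ limit of the $\mu_{\phi_i}$ is the average over $K_{v_0}$ of an $A$-invariant measure $\sigma\in\mathfrak M$.
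\end{lemma}

\begin{proof}
By the classification of the unitary dual, for large $i$ the form $\phi_i$ generates under $\tild G_{v_0}$ an irreducible unitary principal series, with parameter $t_i\to\infty$. In the compact model its vectors are the products $b\tau$ with $b\in L^2(M\bs K_{v_0})$. For $K_{v_0}$-finite $b$, let $\phi_i[b]$ be the corresponding cusp form, with $\phi_i[1]=\phi_i$. It is a Hecke eigenform if $\norm b_2=1$.

Choose an orthogonal basis $X_j$ of the real Lie algebra of $G_{v_0}$ for the Killing form, with $\sprod{X_j}{X_j}=\epsilon_j=\pm1$ and $X_1$ tangent to $A$. With $t_i$ suitably scaled,
\begin{equation}\label{symbol}
X\phi_i[b]=\sqrt{-1}\,t_i\,\phi_i[p_Xb]+O_{X,b}(1),\qquad p_X(k)=\sprod{\Ad(k)X}{X_1},
\end{equation}
the error being measured in $L^2$. Passing to a subsequence, we may assume that $\phi_i[b]\overline{\phi_i[b']}\,dg$ tends to a measure $\mu(b,b')$ on $\XX$ for all $b,b'$.

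Let $\Psi\in C_c^\infty(\XX)$. The integral of $X(\Psi\phi_i[b]\overline{\phi_i[b']})$ vanishes, so \eqref{symbol} gives $\mu(p_Xb,b')=\mu(b,p_Xb')$. Every $K_{v_0}$-finite function on the circle or sphere $M\bs K_{v_0}$ is a polynomial in the $p_X$. Hence $\mu(b,b)=\mu(|b|^2,1)$. It follows that the $K_{v_0}$-average of $\mu(b,b)$ is $\mu(1,1)$ whenever $\norm b_2=1$.

The Casimir operator $\Omega=\sum\epsilon_jX_j^2$ is symmetric, and $\psi=\phi_i[b]$ is an eigenfunction of it. Thus $\sprod{\Omega(\Psi\psi)}{\psi}=\sprod{\Psi\,\Omega\psi}{\psi}$. Expanding, dividing by $t_i$ and using \eqref{symbol}, we obtain
\[ \sum_j\epsilon_j\,\mu(p_{X_j}b,b)(X_j\Psi)=0. \]
Let $b$ run through unit vectors such that $|b|^2$ tends to the Dirac mass at the identity, and let $\sigma\in\mathfrak M$ be a limit point of the $\mu(b,b)$. Then $\norm{(p_{X_j}-p_{X_j}(1))b}_2\to0$. Moreover $p_{X_j}(1)$ is $1$ for $j=1$ and $0$ otherwise. Therefore $\sigma(X_1\Psi)=0$.
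\end{proof}

\subsubsection{Recurrence}

A measure is \emph{recurrent} under a group $H$ if, for every Borel set $E$ and almost every $x\in E$, the set $\{g\in H:xg\in E\}$ is not relatively compact.

\begin{lemma}\label{recurrence}
Every $\sigma\in\mathfrak M$ is recurrent under $G_v$ for all $v\notin S$.
\end{lemma}

\begin{proof}
For a Hecke eigenform, \eqref{fk} and the Cauchy--Schwarz inequality give
\[ s_k^2|\phi(x)|^2\le\int_{K_va^kK_v}|\phi(xg)|^2dg. \]
By Lemma \ref{large}, $\sum_{k=1}^{2N}s_k^2\ge N/18$. Sum over $k$, integrate against nonnegative functions in $C_c(\XX)$, and pass to the limit. This gives
\[ \int_{G_v}\sigma(Eg)\,dg\ge\frac N{18}\,\sigma(E) \]
for every Borel set $E$ and every $N$. If recurrence failed, there would be a set $E$ of positive measure and a compact $C\subset G_v$ such that $x,xg\in E$ implies $g\in C$. For every $x$, the set of $g$ with $xg^{-1}\in E$ would then have volume at most $\vol(C)$. The left side above would be finite, a contradiction.
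\end{proof}

\subsubsection{Measure rigidity}

We use the following case of the theorem of Einsiedler and Lindenstrauss \cite[Theorem 1.1]{EL}. For $\SL(2,\R)$ it is \cite[Theorem 1.1]{Li}.

\begin{theorem}\label{rigidity}
Let $G_1$ be $\SL(2,\R)$ or $\SL(2,\C)$, viewed as a real group, and let $G_2$ be a finite product of algebraic groups over local fields of characteristic zero. Let $\Gamma\subset G_1\times G_2$ be discrete, and let $\sigma$ be an $A$-invariant probability measure on $\Gamma\bs(G_1\times G_2)$. Assume that
\begin{enumerate}
\item $\sigma$ is recurrent under $G_2$;
\item almost every $A$-ergodic component of $\sigma$ has positive entropy;
\item almost every point has finite stabilizer in $M\times G_2$.
\end{enumerate}
Then almost every $A$-ergodic component is the invariant probability measure on a closed orbit of its stabilizer, and this stabilizer contains a connected semisimple subgroup of $G_1$ of real rank one.
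\end{theorem}

\subsection{Two theorems}

The two estimates below supply the remaining hypotheses of Theorem \ref{rigidity}. Their proofs occupy Section \ref{proofs}. Neither imposes a condition at the Archimedean places, so both apply to holomorphic forms as well.

\begin{theorem}\label{escape}
Let $0<\delta<1/(4m)$. For all Hecke eigenforms $\phi$ and all $Y\ge1$,
\[ \mu_\phi(\XX_Y)\ll_\delta Y^{-\delta}. \]
In particular $\mathfrak M$ is a tight family of probability measures.
\end{theorem}

Let $\mathcal B_\varepsilon$ be the ball of radius $\varepsilon$ about the identity of $G_{v_0}$.

\begin{theorem}\label{tube}
Let $C_1\subset G_S$ and $C_2\subset D_{v_0}\times\prod_{v\in S,\,v\ne v_0}G_v$ be compact. For all $\sigma\in\mathfrak M$, $g\in C_1$ and $0<\varepsilon<1$, the image $\TT$ of $gC_2\mathcal B_\varepsilon K^S$ in $\XX$ satisfies
\[ \sigma(\TT)\ll_{C_1,C_2}\varepsilon^{1/(18m)}. \]
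\end{theorem}

\subsection{Proof of Theorem \ref{que}}\label{mainproof}

By Lemma \ref{lift} and Theorem \ref{escape}, it is enough to show that an $A$-invariant $\sigma\in\mathfrak M$ is the Haar measure. For this it suffices to prove invariance under $G_{v_0}$. Indeed, $G_{v_0}$ is a unimodular direct factor of $G(\A)$, so the lift of $\sigma$ to $G(\A)$ is then left invariant under the dense subgroup $G(F)G_{v_0}$.

Choose a place $\mathfrak p\notin S$ above a rational prime that splits completely in $F$. Let $K'$ be any open subgroup of the product of the $K_v$ over the finite places $v\ne\mathfrak p$. By strong approximation,
\[ \XX/K'=\Gamma\bs(G_1\times G_2),\qquad G_1=G_{v_0},\quad G_2=G_{\mathfrak p}\times\prod_{v|\infty,\ v\ne v_0}G_v, \]
where $\Gamma\subset G(F)$ consists of matrices integral away from $\mathfrak p$. We keep the name $\sigma$ for the projection to this space. Since $K'$ is arbitrary, it remains to prove that this projection is $G_1$-invariant.

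We check the hypotheses of Theorem \ref{rigidity}. The first follows from Lemma \ref{recurrence}. For the second, let $a_1\in A$ be nontrivial and let $\mathcal U$ be a small neighbourhood of the identity. For $x$ in a compact set, the Bowen ball $x\bigcap_{|j|\le N}a_1^j\,\mathcal U a_1^{-j}$ lies in a tube as in Theorem \ref{tube}, with $\varepsilon$ exponentially small in $N$. Its measure therefore decays exponentially, at a rate independent of $x$. This is the standard criterion for positive entropy of almost every ergodic component \cite{BL,SV2}. For the third, fix a noncentral $\gamma\in G(F)$. The $g_1\in G_1$ with $g_1^{-1}\gamma g_1\in D_{v_0}$ form at most two cosets of $D_{v_0}$. So the points with a noncentral stabilizer in $M\times G_2$ lie in countably many sets of the form $gC_2K^S$. These are null by Theorem \ref{tube}.

Thus for almost every $x$, the $A$-orbit of $x$ equidistributes to a homogeneous measure $\nu_x$ on $xH_x$, where $H_x$ is the stabilizer of $\nu_x$. Let $\mathfrak h_x$ be the Lie algebra of the normal subgroup $H_x\cap G_1$ of $H_x$. It contains a semisimple algebra of real rank one. If $v_0$ is real, we are done. If $v_0$ is complex, then either $H_x\supset G_1$ or $\mathfrak h_x$ is conjugate to the maximal subalgebra $\mathfrak{sl}(2,\R)$. Call $x$ \emph{exceptional} in the latter case. We must show that the exceptional points form a null set.

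Let $x=\Gamma g$ be exceptional. Put $\mathfrak l=\mathfrak l(g)=\Ad(g_{v_0})\mathfrak h_x$, and let $L\subset G_1$ be the corresponding conjugate of $\SL(2,\R)$. It has index two in its normalizer $N(L)$. The group $gH_xg^{-1}$ projects into $N(L)$. Let $H$ be its subgroup projecting into $L$, so that $\Lambda=\Gamma\cap H$ is a lattice in $H$. Let $\Sigma$ be the real span of $\Lambda$ in $M_2(\C)$. The map $\Lambda g'\mapsto\Sigma g'_{v_0}$ carries the invariant measure of $\Lambda\bs H$ to an $L$-invariant probability measure on a Grassmannian. Such a measure is supported on the fixed points of $L$ \cite{Fu}. Hence $\Sigma L=\Sigma$, and so $\Sigma=\R\oplus\mathfrak l$. Choose a basis $\gamma_1,\dots,\gamma_4\in\Lambda$ of $\Sigma$. It determines $\mathfrak l$, so only countably many $\mathfrak l$ occur. It is also a basis of $M_2(F)$ over $F$.

We claim that the group $\Delta$ of those $\gamma\in\Gamma$ which normalize $\mathfrak l$ is bounded in $G_{\mathfrak p}$. Embed $F$ in $\C$ through $v_0$, and let $F_0=F\cap\R$, a proper subfield. The trace of an element of $N(L)$ is real or purely imaginary, so $\tr(\gamma)^2\in F_0$ for $\gamma\in\Delta$. By the choice of $\mathfrak p$, some other place of $F$ lies above the same place of $F_0$. There $\tr(\gamma)^2$ is integral, and hence it is integral at $\mathfrak p$ too. Thus the four numbers $\tr(\gamma\gamma_j)$ are $\mathfrak p$-integral. The claim follows because the trace form is nondegenerate.

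Suppose that the exceptional points have positive measure. By countability there are $\mathfrak l$ and a compact set $C\subset G_1\times G_2$, whose image is a set of exceptional points of positive measure, such that $\mathfrak l(g)=\mathfrak l$ on $C$. Assume that $gs=\gamma g'$ with $g,g'\in C$, $s\in G_{\mathfrak p}$ and $\gamma\in\Gamma$. Since $s$ commutes with $A$, the measure $\nu_{\Gamma gs}$ is the translate of $\nu_{\Gamma g}$ by $s$. Consequently
\[ \mathfrak l=\mathfrak l(gs)=\mathfrak l(\gamma g')=\Ad(\gamma)\mathfrak l . \]
So $\gamma\in\Delta$, and $s$ lies in a fixed compact set. This contradicts Lemma \ref{recurrence}. \qed

\section{Proofs of Theorems \ref{escape} and \ref{tube}}\label{proofs}

In both proofs we cut the form off to the region in question and apply a sum of operators attached to many places.

\subsection{Proof of Theorem \ref{escape}}

Norms and inner products in this subsection are taken on $\mathcal Y$. Let $N$ be a positive integer, to be chosen in terms of $m$. As $\MM$ is continuous and rapidly decreasing, there is a least $\kappa\ge0$ such that
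\[ \MM(Y)\le\omega(Y):=\kappa\,Y^{-\delta}(1+\log Y)^N\qquad(Y\ge1). \]
We may assume $\kappa>0$, and then equality holds at some $Y_0$. We shall bound $Y_0$ independently of $\phi$. By \eqref{mass} this bounds $\kappa$. The theorem follows, since the logarithm can be absorbed by starting with a slightly larger $\delta$.

Suppose then that $Y_0$ is large. Put $Q=Y_0^{1/(4m)}$ and $\eta=P_{Y_0}\phi$, so that $\norm\eta^2=\omega(Y_0)$. The implied constants in the next lemma and in \eqref{final} depend only on $m$.

\begin{lemma}\label{oneprime}
For every $v\notin S$ with $q_v\le Q$ there is an operator $W_v=\beta V^j$, with $j\in\{1,2\}$ and $|\beta|\le1$, such that $\sprod{\phi}{W_v\eta}$ is positive and
\[ \sprod{\phi}{W_v\eta}\gg\omega(Y_0),\qquad\norm{P_YW_v^*\phi}^2\ll\omega(Y)\quad(Y\ge Y_0). \]
\end{lemma}

\begin{proof}
Let $Y\ge Y_0$. By \eqref{shift}, Lemma \ref{gauss} and the monotonicity of $\MM$, the vectors $P_YV\phi$ and $P_Y\Pi_l\phi$ for $l\le0$ have squared norm at most $\MM(Y)$. For $0<l<m$ we have
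\[ \norm{P_Y\Pi_l\phi}^2\le q^{-1}\omega(Yq^{-2l})\le q^{2l\delta-1}\omega(Y)\le\omega(Y). \]
With $\lambda$ as in Lemma \ref{gauss} and $b=2m+1$, it follows from \eqref{decomp} that
\begin{equation}\label{Ubound}
\norm{P_Y(U-\lambda)\phi}\le b\,\omega(Y)^{1/2}.
\end{equation}

If $|\lambda|\ge2b$, then \eqref{Ubound} gives
\[ |\sprod{U\phi}{\eta}|\ge\tfrac12|\lambda|\,\omega(Y_0),\qquad\norm{P_YU\phi}\le\tfrac32|\lambda|\,\omega(Y)^{1/2}. \]
We take $j=1$ and $|\beta|=|\lambda|^{-1}$.

If $|\lambda|<2b$, then \eqref{Ubound} and \eqref{quadratic} give $\norm{P_YU^j\phi}^2\ll\omega(Y)$ for $j=1,2$. Also, by \eqref{quadratic},
\[ \omega(Y_0)=\lambda\sprod{U\phi}{\eta}-\sprod{U^2\phi}{\eta}. \]
So $|\sprod{U^j\phi}{\eta}|\ge\omega(Y_0)/(2b+1)$ for one of these $j$. We take this $j$ and $|\beta|=1$. In both cases the argument of $\beta$ is chosen to make the inner product positive.
\end{proof}

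Among the places $v\notin S$ with $Q/2<q_v\le Q$, at least half have the same $j$. Let $\PP$ be the set of these. By the prime ideal theorem, $|\PP|$ is at least a constant times $Q/\log Q$. Put
\[ Z=Q^{2mj}\in\{Y_0^{1/2},Y_0\},\qquad\xi=\sum_{v\in\PP}W_v\eta. \]
By \eqref{shift}, $\xi$ is supported where $y>Y_0/Z$, and $Y_0/Z\ge1$. Therefore
\[ |\PP|^2\omega(Y_0)^2\ll\sprod\phi\xi^2\le\omega(Y_0/Z)\,\norm\xi^2 . \]

The diagonal terms of $\norm\xi^2$ contribute at most $|\PP|\,\omega(Y_0)$. For $v\ne v'$ the operators $W_v$ and $W_{v'}^*$ commute, so
\[ \sprod{W_v\eta}{W_{v'}\eta}=\sprod{W_{v'}^*\eta}{W_v^*\eta}. \]
By \eqref{shift}, $W_v^*\eta=P_YW_v^*\phi$ with $Y=Y_0q_v^{2mj}$. This $Y$ lies between $2^{-4m}Y_0Z$ and $Y_0Z$, whence $\omega(Y)\le2\omega(Y_0Z)$. By Lemma \ref{oneprime}, each off-diagonal term is thus $O(\omega(Y_0Z))$. Altogether,
\begin{equation}\label{final}
\begin{split}
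1&\ll\frac{\omega(Y_0/Z)}{|\PP|\,\omega(Y_0)}+\frac{\omega(Y_0/Z)\,\omega(Y_0Z)}{\omega(Y_0)^2}\\
&\le\frac{Z^\delta}{|\PP|}+\left(1-\Big(\frac{\log Z}{1+\log Y_0}\Big)^2\right)^N\le\frac{Y_0^\delta}{|\PP|}+\Big(\frac89\Big)^N,
\end{split}
\end{equation}
provided $\log Y_0\ge2$. Fix $N$ so large that the last term can be absorbed into the left side. We are left with $|\PP|\ll Y_0^\delta$. As $\delta<1/(4m)$, this bounds $Y_0$ in terms of $\delta$, $F$, $n$ and $S$. \qed

\subsection{Proof of Theorem \ref{tube}}

We may assume that $\varepsilon$ is small. Since $\TT$ lies in the interior of a slightly larger tube, we may also assume that $\sigma=\mu_\phi$ for a Hecke eigenform $\phi$. Put $Q=\varepsilon^{-1/(17m)}$, and now let $\PP$ be the set of all $v\notin S$ with $q_v\le Q$. Implied constants may depend on $C_1$ and $C_2$.

\begin{lemma}\label{returns}
Let $v,v'\in\PP$, possibly equal, and let $x\in\TT$. Consider the cosets $sK^S\subset G(\A^S)$ such that $s$ is integral away from $v,v'$ and has entries of valuation at least $-4m$ at $v,v'$. Only $O(1)$ of them satisfy $xs\in\TT$.
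\end{lemma}

\begin{proof}
Fix a representative $g_1k_1$ of $x$ with $g_1\in gC_2\mathcal B_\varepsilon$ and $k_1\in K^S$. If $xs\in\TT$, then $\gamma g_1k_1s\in gC_2\mathcal B_\varepsilon K^S$ for some $\gamma\in G(F)$, and $\gamma$ determines $sK^S$. Such a $\gamma$ is bounded at the places of $S$, and at $v_0$ it is within $O(\varepsilon)$ of $g_{v_0}D_{v_0}g_{v_0}^{-1}$. Its entries have absolute value at most $Q^{4m}$ at $v,v'$ and are integral at the remaining places.

If $\gamma,\gamma'$ are two such elements, the product of the absolute values of any entry of $\gamma\gamma'-\gamma'\gamma$ is $O(\varepsilon Q^{16m})$. This is less than $1$, so they commute by the product formula. If $\tr\gamma=\pm2$, then $\gamma=\pm1+O(\varepsilon^{1/2})$ at $v_0$. Since $\varepsilon^{1/2}Q^{8m}$ is also small, the product formula gives $\gamma=\pm1$.

So these elements are semisimple, and they are simultaneously diagonalizable over an extension of $F$ of degree at most two. Each is determined by its first eigenvalue $\alpha$. The valuations of $\alpha$ are bounded, and they vanish except above $S\cup\{v,v'\}$. Hence there are $O(1)$ possibilities for the ideal $(\alpha)$. Two eigenvalues with the same ideal differ by a unit of degree at most $2[F:\Q]$ whose conjugates are all bounded. There are $O(1)$ such units.
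\end{proof}

By Lemma \ref{large}, for each $v\in\PP$ we can pick $k\in\{1,2\}$ with $|s_k|\ge1/3$. Put $E_v=s_k^{-1}T_{v,k}$, so that $E_v\phi=\phi$. Let $\eta$ be the product of $\phi$ with the characteristic function of $\TT$. With norms now taken on $\XX$,
\[ |\PP|\,\sigma(\TT)=\Big\langle\phi,\sum_{v\in\PP}E_v^*\eta\Big\rangle\le\Big\Vert\sum_{v\in\PP}E_v^*\eta\Big\Vert. \]
The operator $E_vE_{v'}^*$ is a linear combination of translations by the cosets of Lemma \ref{returns}. By \eqref{fk}, its coefficients are $O(q_v^{-1}q_{v'}^{-1})$ if $v\ne v'$, and $O(1)$ if $v=v'$. Lemma \ref{returns} and Schur's test therefore give
\[ \Big\Vert\sum_{v\in\PP}E_v^*\eta\Big\Vert^2\ll\Big(|\PP|+\big(\textstyle\sum_{v\in\PP}q_v^{-1}\big)^2\Big)\sigma(\TT)\ll|\PP|\,\sigma(\TT). \]
Hence $\sigma(\TT)\ll|\PP|^{-1}\ll(\log Q)/Q\ll\varepsilon^{1/(18m)}$. \qed

\section{An Application}\label{application}

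Let $\varphi$ be an even Hecke--Maass cusp form for $\SL(2,\Z)$ with eigenvalue $\frac14+r^2$, where $r>0$. For a fundamental discriminant $d$, including $d=1$, let $\chi_d$ be the associated character.

\begin{theorem}\label{twist}
For every $\varepsilon>0$ there is $r_0$ such that, if $r\ge r_0$, then $L(\frac12,\varphi\times\chi_d)\ne0$ for some fundamental discriminant $d$ with $|d|\le\varepsilon r$.
\end{theorem}

\begin{remark}
The parity condition is necessary, since every quadratic twist of an odd form of level one has root number $-1$.
\end{remark}

\begin{proof}
We use the Shimura correspondence and Waldspurger's formula for Maass forms \cite{KS,BM,DIT}. They attach to $\varphi$ a cuspidal Hecke eigenform $\psi$ of weight $\frac12$ for $\Gamma_0(4)$, with eigenvalue $(1+r^2)/4$ and with the following properties.
\begin{itemize}
\item The Fourier coefficients $b(l)$ vanish unless $l=dk^2$ with $d$ fundamental and $k\ge1$.
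\item $b(dk^2)$ is a multiple of $b(d)$.
\item $|b(d)|^2$ is a positive multiple of $L(\frac12,\varphi\times\chi_d)$.
\end{itemize}
We normalize $\psi$ to have norm one on $\Gamma_0(4)\bs\mathbb H$ for the measure $dx\,dy/y^2$, which has total mass $2\pi$.

Suppose the theorem fails for some $\varepsilon$ along a sequence with $r\to\infty$. Then $b(l)=0$ for $|l|\le\varepsilon r$. Integrating the eigenvalue equation by parts gives
\[ \int_{\Gamma_0(4)\bs\mathbb H}\Big(|y\partial_y\psi|^2+\big|(y\partial_x-\tfrac i4)\psi\big|^2\Big)\frac{dx\,dy}{y^2}=\frac{1+r^2}4+\frac1{16}\le r^2 . \]
For $Y\ge1$, the region $0\le x<1$, $y>Y$ embeds in the quotient. There $y\partial_x-\frac i4$ multiplies the $l$-th Fourier mode by a number of modulus $|2\pi ly-\frac14|\ge|l|Y$. By Parseval's identity,
\[ \int_Y^\infty\!\!\int_0^1|\psi|^2\frac{dx\,dy}{y^2}\le\frac1{\varepsilon^2Y^2}. \]
By Theorem \ref{que} and Remark \ref{classical}, the left side tends to $1/(2\pi Y)$. This is impossible once $Y>2\pi\varepsilon^{-2}$.
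\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} E. M. Baruch and Z. Mao, \emph{A generalized Kohnen--Zagier formula for Maass forms}, J. London Math. Soc. 82 (2010).

\bibitem{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).

\bibitem{dFST} A. de Faveri and Z. Shem-Tov, \emph{Non-escape of mass for arithmetic quantum limits on hyperbolic $4$-manifolds}, arXiv:2405.04221.

\bibitem{DIT} W. Duke, \"O. Imamo\u{g}lu and \'A. T\'oth, \emph{Geometric invariants for real quadratic fields}, Ann. of Math. 184 (2016).

\bibitem{EL} M. Einsiedler and E. Lindenstrauss, \emph{On measures invariant under diagonalizable actions: the rank-one case and the general low-entropy method}, J. Mod. Dyn. 2 (2008).

\bibitem{Fu} H. Furstenberg, \emph{A note on Borel's density theorem}, Proc. Amer. Math. Soc. 55 (1976).

\bibitem{Ge} S. Gelbart, \emph{Weil's representation and the spectrum of the metaplectic group}, Lecture Notes in Math. 530, Springer, 1976.

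\bibitem{HK} J. Hoffstein and A. Kontorovich, \emph{The first non-vanishing quadratic twist of an automorphic $L$-series}, preprint, 2010.

\bibitem{KS} S. Katok and P. Sarnak, \emph{Heegner points, cycles and Maass forms}, Israel J. Math. 84 (1993).

\bibitem{Ku} T. Kubota, \emph{On automorphic functions and the reciprocity law in a number field}, Kinokuniya, Tokyo, 1969.

\bibitem{LR} S. Lester and M. Radziwi{\l}{\l}, \emph{Quantum unique ergodicity for half-integral weight automorphic forms}, Duke Math. J. 169 (2020).

\bibitem{Li} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).

\bibitem{Mo} C. C. Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).

\bibitem{PRR} Y. Petridis, N. Raulf and M. Risager, \emph{Double Dirichlet series and quantum unique ergodicity of weight one-half Eisenstein series}, Algebra Number Theory 8 (2014).

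\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem{STS} Z. Shem-Tov and L. Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, preprint, 2022.

\bibitem{Sh} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. 97 (1973).

\bibitem{SV1} L. Silberman and A. Venkatesh, \emph{On quantum unique ergodicity for locally symmetric spaces}, Geom. Funct. Anal. 17 (2007).

\bibitem{SV2} L. Silberman and A. Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, Contemp. Math. 739, Amer. Math. Soc., 2019.

\bibitem{So} K. Soundararajan, \emph{Quantum unique ergodicity for $\SL_2(\Z)\bs\mathbb H$}, Ann. of Math. 172 (2010).

\bibitem{Za} A. Zaman, \emph{Escape of mass on Hilbert modular varieties}, M.Sc. thesis, University of British Columbia, 2012.

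\end{thebibliography}

\end{document}
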